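# First-order deconfinement in SU(N) lattice gauge theory at large N

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study SU(N) gauge theory on $\mathbb Z^d$, $d\ge2$, with the Kogut–Susskind Hamiltonian at positive temperature. Borgs and Seiler proved that for $d\ge3$ this theory deconfines when heated. The transition has long been expected to be of first order when $N$ is large. We prove that a first-order transition occurs for every sufficiently large finite $N$, provided the 't Hooft coupling exceeds a constant independent of $N$. The latent heat is of order $N^2$, the transition lies strictly below the Hagedorn temperature of the electric flux strings, and the eigenvalue distribution of the Polyakov loop jumps. For $d\ge3$, centre symmetry is broken immediately above the transition temperature.

## 1. Introduction

### 1.1 Gauge fields at positive temperature

A basic prediction about non-abelian gauge fields is that confinement is lost on heating. Polyakov [18] and Susskind [20] found this effect in the Hamiltonian lattice theory of Kogut and Susskind [14] at strong coupling.

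In that theory each edge $b$ carries a matrix $U_b\in G=\mathrm{SU}(N)$, which is inverted when $b$ is reversed. Give $\mathfrak{su}(N)$ the inner product $N\operatorname{Tr}X^*Y$. Let $\Delta$ be the corresponding Laplacian on $G$, and let $C_b$ be $-\Delta$ acting on $U_b$. The Hamiltonian is
$$H=\sum_bC_b-\kappa N\sum_P\operatorname{Re}\operatorname{Tr}U_P,\tag{1.1}$$
where $U_P$ is the product around the plaquette $P$. It acts on gauge-invariant wave functions. Up to a numerical factor, $\kappa$ is the inverse square of the 't Hooft coupling $g^2N$.

Deconfinement at high temperature was proved by Borgs and Seiler [6] for $d\ge3$; see also Tomboulis and Yaffe [23]. These works do not determine the order of the transition. In $d=3$ it is expected to be of first order for all $N\ge3$ [21], and simulations find a latent heat proportional to $N^2$ [17]. Saddle-point calculations at $N=\infty$ point the same way [3, 7].

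Rigorous first-order transitions are known for Potts gauge models with many states [15]. For continuous groups, van Enter and Shlosman [9] obtained a bulk transition after replacing the plaquette action by a high power of itself. To our knowledge, a first-order *thermal* transition has not been proved for SU(N) gauge theory for any $N$, $d$ or coupling. We prove one here for (1.1).

### 1.2 The mechanism

We use chessboard estimates, as Biskup and Kotecký [4] did for non-convex gradient fields. They write the bond weight as a mixture of Gaussian weights indexed by a bond variable, and compare periodic patterns by Gaussian calculations. Chessboard estimates then turn the comparison into phase coexistence.

The Polyakov loops of (1.1) interact through a formally similar mixture; see (2.2). The Gaussian is the heat kernel on $G$, and the bond variable is the parallel transporter.

In our setting the Gaussian approximation alone predicts no barrier. A flux string has energy about one per edge and $2d-1$ ways to continue, so the cold state becomes linearly unstable at the inverse Hagedorn temperature
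$$\beta_H=\log(2d-1).$$
The barrier comes from mixing different stiffnesses. The energy of $n$ flux quanta on one edge depends on the shape of their Young diagram, and summing over shapes gives a gain of order $n^2/N^2$. This lets a hot state win while the cold state is still locally stable.

## 2. Main results

### 2.1 The Polyakov-loop measure

We work on the torus $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$ with $L\in10\mathbb N$. Let $\mu$ be the Haar probability measure. For $\Omega\in G^{\mathbb T_L}$, let $\mathcal G_\Omega$ be the operator induced by $U_{xy}\mapsto\Omega_xU_{xy}\Omega_y^{-1}$. The trace over gauge-invariant states is
$$Z_L(\beta)=\int w(\Omega)\prod_x\mu(d\Omega_x),\qquad w(\Omega)=\operatorname{Tr}\big(\mathcal G_\Omega e^{-\beta H}\big).\tag{2.1}$$

Write $\gamma_t$ for the kernel of $e^{t\Delta}$, and $\chi_\alpha$, $C_\alpha$ for the irreducible characters and their eigenvalues under $-\Delta$. Put
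$$K_t(\Omega,\Omega')=\int\gamma_t\big(U^{-1}\Omega U\Omega'^{-1}\big)\,\mu(dU)=\sum_\alpha e^{-tC_\alpha}\chi_\alpha(\Omega)\overline{\chi_\alpha(\Omega')}.\tag{2.2}$$
This is the kernel of $e^{t\Delta}$ on class functions.

The Feynman–Kac formula expresses $w$ as a path integral. Each edge $xy$ carries a Haar-distributed starting point $U$ and an unnormalized Brownian bridge of duration $\beta$ from $U$ to $\Omega_xU\Omega_y^{-1}$. The total mass on that edge is $K_\beta(\Omega_x,\Omega_y)$. The paths are weighted by $\exp\{\kappa N\int_0^\beta\sum_P\operatorname{Re}\operatorname{Tr}U_P(s)\,ds\}$. In particular $w>0$, and
$$\Big|\log w(\Omega)-\sum_{xy}\log K_\beta(\Omega_x,\Omega_y)\Big|\le d^2\beta|\kappa|N^2L^d.\tag{2.3}$$

Let $\mathbb P_L$ be the probability measure with density $w/Z_L$, and $\mathbb E_L$ its expectation. The matrices $\Omega_x$ are the *Polyakov loops*. Their law is invariant under multiplying all of them by one element of the centre $\mathbb Z_N$. We use the order parameters
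$$u_n(\Omega)=\frac1N\operatorname{Tr}\Omega^n,\qquad q(\Omega)=\sum_{n\ge1}\frac{|u_n(\Omega)|^2}{n^2}.$$
Thus $q$ measures how far the eigenvalues are from being uniformly spread on the circle.

Removing an edge or a plaquette changes $\log Z_L$ by an amount bounded uniformly in $L$. So $\Phi(\beta)=\lim_LL^{-d}\log Z_L(\beta)$ exists, and it is convex. The energy densities on the hot and cold sides of $\beta$ are
$$\mathcal E_+(\beta)=-\Phi'(\beta-),\qquad\mathcal E_-(\beta)=-\Phi'(\beta+).$$

### 2.2 The transition

**Theorem 2.1.** *For every $d\ge2$ there are $c>0$ and an interval $I=[\beta_-,\beta_+]\subset(\beta_H,\infty)$ with the following property. Given $\epsilon\in(0,c)$, there are $\kappa_0>0$ and $N_0$ such that, for all $|\kappa|\le\kappa_0$ and $N\ge N_0$, some $\beta_{\rm t}$ in the interior of $I$ satisfies*
$$\mathcal E_+(\beta_{\rm t})\ge cN^2,\qquad\mathcal E_-(\beta_{\rm t})\le\epsilon N^2.$$
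*In particular, $\Phi$ is not differentiable at $\beta_{\rm t}$.*

The Polyakov loop jumps at the same point.

**Theorem 2.2.** *The constants in Theorem 2.1 can be chosen so that also*
$$\liminf_{L\to\infty}\mathbb E_L\,q(\Omega_0)\ge c\quad\text{for }\beta\in[\beta_-,\beta_{\rm t}),$$
$$\limsup_{L\to\infty}\mathbb E_L\,q(\Omega_0)\le\epsilon\quad\text{for }\beta\in(\beta_{\rm t},\beta_+].$$

In three or more space dimensions the hot phase has long-range order.

**Theorem 2.3.** *Let $d\ge3$ and $\kappa\ge0$. There is $n_0=n_0(d)$ such that, with $c$ decreased and $N_0>n_0$ increased if necessary,*
$$\liminf_{L\to\infty}\sum_{n=1}^{n_0}\mathbb E_L\Big|L^{-d}\sum_xu_n(\Omega_x)\Big|^2\ge c\qquad\text{for }\beta\in[\beta_-,\beta_{\rm t}).$$

Since $u_n$ transforms non-trivially under $\mathbb Z_N$ for $0<n<N$, this is spontaneous breaking of centre symmetry.

Theorems 2.1 and 2.2 are proved in Sect. 4.3, and Theorem 2.3 in Sect. 5.2.

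### 2.3 Discussion

The two standard signs of deconfinement at large $N$ are a thermal energy of order $N^2$ [22] and a non-uniform eigenvalue distribution [1]. We find that both jump at one temperature. The constant $\kappa_0$ does not depend on $N$, so the magnetic term is itself of order $N^2$.

A linear instability pre-empted through a quartic term is the scenario described in [1] for weakly coupled theories on a sphere. There a sharp transition exists only at $N=\infty$. Ours occurs at finite $N$, in infinite volume.

The results have limits. They do not cover $N=3$ or the continuum limit. Just below the transition temperature we show that the order parameter is small, but not that long-range order is absent. We also do not identify which winding $n\le n_0$ orders; one expects that $n=1$ does.

### 2.4 Outline of the proof

By Cauchy–Schwarz, every pattern of Polyakov loops is dominated by homogeneous ones. This reduces the comparison of patterns to a one-matrix integral, studied in Sect. 3. Whether that integral is exponentially large in $N^2$ is a question about hypercontractivity of $e^{\beta\Delta}$.

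Slightly above $\beta_H$, the relevant inequality fails globally (Proposition 3.3) but holds near the uniform eigenvalue distribution (Proposition 3.4). So a barrier separates the cold and hot patterns.

In Sect. 4, chessboard estimates and a contour argument show that the two patterns rarely occur together. Two local perturbations, each favouring one phase, then yield the latent heat. Sect. 5 adapts the infrared bound of [6] to multiply wound loops.

From now on $c$, $C$ and $O(\cdot)$ depend only on $d$ unless stated otherwise, and $N$ is large.

## 3. One-site calculations

In this section $t\in[\beta_H,T]$, where $T=2\beta_H+4$. All sets and functions are invariant under conjugation. Define
$$k_t(\Omega)=K_t(\Omega,\Omega),\qquad Q_t(A)=\int_Ak_t^d\,d\mu,\qquad Q_t=Q_t(G).$$
By (2.2), $k_t\ge1$, the map $t\mapsto k_t$ is non-increasing and log-convex, and
$$K_t(\Omega,\Omega')\le\sqrt{k_t(\Omega)k_t(\Omega')}.\tag{3.1}$$

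### 3.1 Conjugacy classes

Each class has unique eigenvalue angles with $\theta_1\le\dots\le\theta_N\le\theta_1+2\pi$ and $\sum\theta_j=0$. Set
$$\theta^0_j=\frac{\pi(2j-N-1)}N,\qquad\phi=\sqrt N(\theta-\theta^0),\qquad r=|\phi|/N.$$
Then $\phi$ ranges over a simplex of dimension $N-1$. Two classes have representatives at Riemannian distance at most $|\phi-\phi'|$.

By Weyl's formula, $\phi$ has density proportional to $e^{-V}$ under $\mu$, where
$$V=-\sum_{i<j}\log|z_i-z_j|^2,\qquad z_j=e^{i\theta_j}.$$
The class of the Brownian motion generated by $\Delta$ solves $d\phi=-\nabla V\,dt+\sqrt2\,dW$ and stays in the open simplex.

We use the following standard facts [2, 5, 12]. Suppose $\operatorname{Hess}V\ge\rho>0$ on a convex open set $B$, and let $\mu_B=\mu(\cdot\mid B)$. Then $\operatorname{Ent}_{\mu_B}(g^2)\le\frac2\rho\int|\nabla g|^2d\mu_B$, which has two consequences.

- A 1-Lipschitz function exceeds its $\mu_B$-mean by $s$ with probability at most $e^{-\rho s^2/2}$.
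- The semigroup killed on leaving $B$, at time $t/2$, is a contraction from $L^{p'}(\mu_B)$ to $L^2(\mu_B)$ whenever $p'\ge1+e^{-\rho t}$.

**Lemma 3.1.**

(a) *$q=r^2/2+\pi^2/(6N^2)$. In particular $r\le2$.*

(b) *$\operatorname{Hess}V\ge1/2$ everywhere. For every $\rho<1$ there is $\delta_0>0$ such that $\operatorname{Hess}V\ge\rho$ on $\{r<\delta_0\}$ for all large $N$.*

(c) *$\int|\phi|^2d\mu=O(\log N)$, and $\mu(r\ge s)\le e^{-s^2N^2/4+O(N\log N)}$ uniformly in $s\ge0$.*

*Proof.* (a) For $0\le a\le2\pi$ we have $\sum_{n\ge1}n^{-2}\cos na=(a-\pi)^2/4-\pi^2/12$. Hence $N^2q$ equals $\frac12\sum_{i<j}(\theta_j-\theta_i-\pi)^2$ plus a constant. Its gradient is $N(\theta-\theta^0)$, and its value at $\theta^0$ is $\pi^2/6$.

(b) For real $v$ with $\sum v_i=0$,
$$\operatorname{Hess}V(v,v)=\frac1N\sum_{i\ne j}\frac{(v_i-v_j)^2}{|z_i-z_j|^2}.$$
The first claim follows from $|z_i-z_j|\le2$. For the second, take $s\in(0,1)$ and use, on the unit circle,
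$$\frac1{|1-z|^2}\ge\frac s{|1-sz|^2}=\frac s{1-s^2}\sum_{n\in\mathbb Z}s^{|n|}z^n.$$
This gives
$$\operatorname{Hess}V(v,v)\ge\frac{2s}{1-s^2}\Big[\Big(1-2\sum_{n\ge1}s^n|u_n|\Big)|v|^2-\frac1N\sum_{n\ne0}s^{|n|}\Big|\sum_iv_iz_i^n\Big|^2\Big].$$
The last term is at most $|v|^2$ times the norm of the Gram matrix $(s^{(|n|+|m|)/2}u_{n-m})_{n,m\ne0}$. Since $|u_n|\le|n|\sqrt q$ for $n\ne0$, that norm is at most $s+C_s\sqrt q$. Therefore $\operatorname{Hess}V\ge2s/(1+s)-C_s'\sqrt q$. Choose $s$ close to one and apply (a).

(c) On $\mathrm U(N)$, the mean of $|\operatorname{Tr}U^n|^2$ is $\min(n,N)$ [8]. The same holds on $\mathrm{SU}(N)$, because scalar phases do not affect this quantity. Now (a) gives the first claim. Concentration with $\rho=1/2$ gives the second. ∎

**Lemma 3.2.** *There is $C_1$ such that $\log K_t(\Omega,\Omega')$ is $C_1N$-Lipschitz in each of $\phi,\phi'$, and $C_1N^2$-Lipschitz in $t$.*

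*Proof.* The group has non-negative Ricci curvature, dimension $m<N^2$ and diameter at most $2\pi N$. The Li–Yau inequality [16] and its Harnack form give
$$|\nabla\log\gamma_t|^2-\partial_t\log\gamma_t\le\frac m{2t},\qquad A:=\max\gamma_{t/2}\le e^{CN^2}\min\gamma_t.$$
Hamilton's estimate [13] states that a solution $0<u\le A$ of the heat equation on such a manifold satisfies
$$s\big(\partial_s\log u+|\nabla\log u|^2\big)\le m+4\log(A/u).$$
Apply it to $u=\gamma_{t/2+s}$ at $s=t/2$. Together the two bounds give $|\nabla\log\gamma_t|\le CN$ and $|\partial_t\log\gamma_t|\le CN^2$. These pass through the integral in (2.2). ∎

We record two consequences. First, $\int K_t(\cdot,\Omega')d\mu=1$, and $\mu(r\le s)\ge1/2$ for fixed $s>0$ and large $N$. So
$$K_t(\Omega,\Omega')\le2e^{2C_1sN^2}\qquad\text{if }r(\Omega)\le s.\tag{3.2}$$

Second, call a set a *cell* if its diameter in the variable $\phi$ is at most one. Every set is a disjoint union of $e^{O(N\log N)}$ cells. For a cell $A$, the kernel $K_t$ is constant on $A\times A$ up to a factor $e^{O(N)}$. Thus, if $\mu(A)>0$,
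$$Q_t(A)=e^{O(N)}\,\langle1_A,e^{t\Delta}1_A\rangle^d\,\mu(A)^{1-2d}.\tag{3.3}$$

### 3.2 Gain of the hot pattern

Let $p=2d/(2d-1)=1+e^{-\beta_H}$.

**Proposition 3.3.** *There are $\beta_1\in(\beta_H,\beta_H+1]$ and $c_1>0$ such that $Q_t\ge e^{c_1N^2}$ for all $t\le\beta_1$.*

*Proof.* By (3.1) and Hölder's inequality, $\langle g,e^{t\Delta}g\rangle\le\|g\|_p^2\,Q_t^{1/d}$ for $g\ge0$. We take $t\le\beta_H+1$ and
$$g=\exp(2y\operatorname{Re}\operatorname{Tr}\Omega),\qquad y=aN,$$
where $a>0$ is a small constant depending only on $d$.

We use standard facts about tableaux and the Robinson–Schensted correspondence [19, Ch. 7]. Write $f_\lambda$ and $f_{\nu/\lambda}$ for numbers of standard tableaux, and $\ell(\lambda)$ for the number of rows. For $\lambda\vdash n$, let $\mathrm{Pl}(\lambda)=f_\lambda^2/n!$ be the Plancherel measure.

*Step 1: the norm.* On $\mathrm U(N)$, the mean of $|\operatorname{Tr}U|^{2m}$ is $\sum_{\lambda\vdash m,\,\ell(\lambda)\le N}f_\lambda^2\le m!$. Hence the mean of $\exp(2py\operatorname{Re}\operatorname{Tr}U)$ is at most $e^{p^2y^2}$.

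Multiplying a Haar element of $\mathrm{SU}(N)$ by $e^{is}$, with $s$ uniform in $[0,2\pi/N)$, gives a Haar element of $\mathrm U(N)$. This changes the trace by at most $2\pi$. So
$$\|g\|_p^2\le e^{2py^2+O(N)}.\tag{3.4}$$

*Step 2: character coefficients.* Let $n=\lfloor y^2e^{-t}\rfloor$. Call $\lambda\vdash n$ *short* if $\ell(\lambda)\le N/4$. For short $\lambda,\sigma$, consider the composite representation (cf. [11]) with highest weight
$$[\lambda,\sigma]=(\lambda_1,\lambda_2,\dots,0,\dots,0,\dots,-\sigma_2,-\sigma_1).$$
These representations are inequivalent on $\mathrm{SU}(N)$. For a weight $\alpha$ of sum zero, $C_\alpha=N^{-1}\sum_i\alpha_i(\alpha_i+N+1-2i)$. This gives
$$C_{[\lambda,\sigma]}=2n+\frac2N\big(\operatorname{ct}\lambda+\operatorname{ct}\sigma\big),\qquad\operatorname{ct}\lambda=\sum_{(i,j)\in\lambda}(j-i).\tag{3.5}$$

Expand $g=e^{y\overline{\operatorname{Tr}\Omega}}e^{y\operatorname{Tr}\Omega}$ by Pieri's rule. All terms are non-negative, so we may discard some. Keep those that first build a diagram $\nu\supset\lambda$ with $n+m$ boxes and at most $N/2$ rows. They then remove $\nu/\lambda$ and build the negative part $\sigma$, interleaved in any of $\binom{n+m}m$ ways. The coefficient of $\chi_{[\lambda,\sigma]}$ in $g$ is therefore at least
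$$\frac{y^{2n}f_\lambda f_\sigma}{n!^2}\sum_{m\ge0}\frac{y^{2m}}{m!}\,\pi_m,\qquad\pi_m=\sum_{\substack{\nu\vdash n+m\\ \ell(\nu)\le N/2}}\frac{n!\,f_\nu f_{\nu/\lambda}}{(n+m)!\,f_\lambda}.$$

Here $\pi_m$ is the probability that a uniform permutation of $n+m$ letters has a shape with at most $N/2$ rows, given that its first $n$ letters have shape $\lambda$. The number of rows is the length of the longest decreasing subsequence. The relative order of the last $m$ letters is independent of that of the first $n$. Hence, with $j=\lceil N/4\rceil$,
$$1-\pi_m\le\binom mj\frac1{j!}\le\Big(\frac{e^2m}{j^2}\Big)^j\le\frac12\qquad\text{for }m\le2y^2,$$
if $a$ is small. By Markov's inequality for the Poisson law, the sum over $m$ is at least $e^{y^2}/4$.

Parseval's identity, (3.5) and Stirling's formula now give
$$\langle g,e^{t\Delta}g\rangle\ge e^{2y^2(1+e^{-t})-O(\log N)}\,\Sigma^2,\qquad\Sigma=\sum_{\lambda\text{ short}}\mathrm{Pl}(\lambda)\,e^{-2t\operatorname{ct}\lambda/N}.\tag{3.6}$$

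*Step 3: mixing over shapes.* Let $M=\lceil N/t\rceil$. Let $P_M$ be the law of the transposed Robinson–Schensted shape of a uniform word in $\{1,\dots,M\}^n$. The hook-content formula gives
$$P_M(\lambda)=\mathrm{Pl}(\lambda)\prod_{(i,j)\in\lambda}\Big(1-\frac{j-i}M\Big)\le\mathrm{Pl}(\lambda)\,e^{-\operatorname{ct}\lambda/M}.$$
The sum of all transpositions acts as the scalar $\operatorname{ct}\lambda$ in the representation $\lambda$ of $S_n$. Each transposition has normalized trace $1/M$ on $(\mathbb C^M)^{\otimes n}$. By Schur–Weyl duality, the $P_M$-mean of $\operatorname{ct}\lambda$ is therefore $-n(n-1)/(2M)$.

If $\lambda$ is not short, the word has a weakly increasing subsequence of length $j=\lceil N/4\rceil$. For small $a$ this has probability at most
$$\binom nj\binom{M+j}jM^{-j}\le\Big(\frac{e^2n(M+j)}{j^2M}\Big)^j\le2^{-j}.$$
Since $|\operatorname{ct}\lambda|\le n^2$, conditioning on shortness changes the mean by $o(1)$. Jensen's inequality under the conditioned law yields
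$$\log\Sigma\ge\Big(\frac{2t}N-\frac1M\Big)\frac{n(n-1)}{2M}-o(1)\ge\Big(\tfrac12t^2e^{-2t}a^4-o(1)\Big)N^2.$$

Combining this with (3.4) and (3.6),
$$\frac{\log Q_t}{dN^2}\ge2a^2\big(e^{-t}-e^{-\beta_H}\big)+t^2e^{-2t}a^4-o(1).$$
The limit of the right side is positive at $t=\beta_H$, hence also at some $\beta_1>\beta_H$. Monotonicity of $Q_t$ covers $t\le\beta_1$. ∎

We now fix
$$\beta_H<\beta_*<\beta_-<\beta_1,\qquad\beta_+=2\beta_1+1.$$
Note that $\beta_++1\le T$.

### 3.3 Stability of the cold pattern

**Proposition 3.4.** *There are $\delta,\vartheta>0$ such that*
$$Q_t(A)\le e^{O(N\log N)}\mu(A)^\vartheta\tag{3.7}$$
*in each of the following cases:*

(a) *$t\ge\beta_*$ and $A\subset\{r\le\delta\}$;*

(b) *$t\ge2\beta_1$ and $A$ is arbitrary.*

*Proof.* It suffices to treat cells, at $t=\beta_*$ and $t=2\beta_1$ respectively. Choose $\rho<1$ with $p':=1+e^{-\rho\beta_*}<p$. Put
$$\vartheta=\min\{1/2,\ 2d/p'-(2d-1)\}>0.$$
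By (3.3), a cell satisfies (3.7) as soon as
$$\langle1_A,e^{t\Delta}1_A\rangle\le3\mu(A)^{2/p'}.\tag{3.8}$$

In case (b), (3.8) follows from hypercontractivity on the whole simplex. There the curvature bound is $1/2$, and $1+e^{-t/2}\le p'$.

For (a), take $\delta_0$ from Lemma 3.1(b), let $B=\{r<\delta_0\}$, and require $\delta\le\delta_0/2$. The left side of (3.8) is the probability that the stationary diffusion is in $A$ at times $0$ and $t$. By hypercontractivity on $B$, paths that stay in $B$ contribute at most
$$\mu(B)\big(\mu(A)/\mu(B)\big)^{2/p'}\le2\mu(A)^{2/p'}.$$

For the remaining paths, note that $V$ is convex and $\nabla V(0)=0$, so $\phi\cdot\nabla V\ge0$. By Itô's formula,
$$d|\phi|^2\le2N\,dt+2\sqrt2\,\phi\cdot dW.$$
To leave $B$ from $\{r\le\delta_0/2\}$, the martingale part must reach $\delta_0^2N^2/2$. Up to the exit time, its quadratic variation is at most $8\delta_0^2N^2t$. This has probability at most $e^{-c_2N^2}$, with $c_2=\delta_0^2/(64\beta_*)$.

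If $\mu(A)\ge e^{-c_2N^2/2}$, this error is at most $\mu(A)^2$, and (3.8) follows. Otherwise (3.2) gives
$$Q_t(A)\le2^de^{2dC_1\delta N^2}\mu(A)\le2^d\mu(A)^{1/2},$$
provided $\delta\le c_2/(8dC_1)$. ∎

Call $\Omega$ *hot* if $r(\Omega)>\delta$, and *cold* otherwise. We use the same words for a site $x$, according to $\Omega_x$.

## 4. Proof of the first-order transition

Throughout this section $\beta\in I$, $k=k_\beta$ and $Q=Q_\beta\ge1$. The symbol $\eta$ denotes a quantity bounded by $C(|\kappa|+N^{-1}\log N)$, which may change from line to line. We take $|\kappa|$ small and $N$ large, so that $\eta$ is smaller than any prescribed constant.

### 4.1 Chessboard estimates

Consider a reflection of $\mathbb T_L$ in a pair of opposite coordinate planes of sites. In the path integral of Sect. 2.1, condition on the Polyakov loops and the paths in these planes. The two halves are then independent and are mirror images in law. Thus $\mathbb P_L$ is reflection positive.

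Tile the torus by closed cubes of side 5, and let $\Theta_D$ be the composition of reflections carrying a reference cube to the cube $D$. The chessboard estimate [10] states that bounded functions $F_i\ge0$ on the reference cube and distinct cubes $D_i$ satisfy
$$\mathbb E_L\prod_i\Theta_{D_i}F_i\le\prod_i\Big(\mathbb E_L\prod_D\Theta_DF_i\Big)^{(5/L)^d}.\tag{4.1}$$

Call a family of edges *separated* if, for some translate of the tiling, its members lie in the interiors of distinct cubes, endpoints included. Two edges at $\ell^\infty$-distance greater than 5 are separated, since their endpoints occupy at most four residues modulo 5 in each coordinate. By averaging over translates, any $j$ edges contain a separated family of size at least $cj$.

For a function $F\ge0$ of two conjugacy classes, define
$$\langle\!\langle F\rangle\!\rangle=Q^{-2}\iint F(\Omega,\Omega')\,K_\beta(\Omega,\Omega')\,k(\Omega)^{d-1/2}k(\Omega')^{d-1/2}\,d\mu\,d\mu.$$

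**Lemma 4.1.** *For separated edges $x_iy_i$ and bounded $F_i\ge0$,*
$$\mathbb E_L\prod_iF_i(\Omega_{x_i},\Omega_{y_i})\le\prod_i\Big(e^{\eta N^2}\langle\!\langle F_i\rangle\!\rangle\Big).$$

*Proof.* Some cell $A$ has $Q_\beta(A)\ge e^{-O(N\log N)}Q$. Restrict all $\Omega_x$ to $A$ in (2.1). By (2.3) and Lemma 3.2,
$$Z_L\ge\big(e^{-\eta N^2}Q\big)^{L^d}.$$

Reflecting $F_i$ to all cubes places one copy on each of $(L/5)^d$ vertex-disjoint edges. Apply (2.3), and then (3.1) on every other edge. The integral factorizes and is at most
$$\big(e^{\eta N^2}Q\big)^{L^d}\langle\!\langle F_i\rangle\!\rangle^{(L/5)^d}.$$
Divide the two bounds and use (4.1). ∎

### 4.2 Contours on the torus

For $F=1_A(\Omega)$, (3.1) gives $\langle\!\langle F\rangle\!\rangle\le Q_\beta(A)/Q$. Propositions 3.3 and 3.4 and Lemma 3.1(c) then imply
$$\mathbb P_L\big(s\le r(\Omega_0)\le\delta\big)\le e^{(\eta-\vartheta s^2/4)N^2},\tag{4.2}$$
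$$\mathbb P_L(0\text{ cold})\le e^{-cN^2}\ \text{ if }\beta\le\beta_1,\qquad\mathbb P_L(0\text{ hot})\le e^{-cN^2}\ \text{ if }\beta\ge2\beta_1.\tag{4.3}$$

**Lemma 4.2.** *There is $c_3>0$ such that $\mathbb P_L(x\text{ hot},\ y\text{ cold})\le e^{-c_3N^2}$ for all $x,y,L$ and $\beta\in I$.*

*Proof.* Call an edge *bad* if it joins a hot site to a cold one. Fix $s\in(0,\delta)$ with $2C_1s\le\delta^2/(16d)$.

As in (4.2), the event that the cold endpoint has $r\ge s$ contributes at most $e^{(\eta-\vartheta s^2/4)N^2}$ to $\langle\!\langle1_{\rm bad}\rangle\!\rangle$. If the cold endpoint has $r<s$, use (3.2) and Hölder's inequality in the form
$$\int_{\rm hot}k^{d-1/2}d\mu\le Q\,\mu(\mathrm{hot})^{1/(2d)}.$$
This contribution is at most $\exp\{(\eta+2C_1s-\delta^2/(8d))N^2\}$. Hence $\langle\!\langle1_{\rm bad}\rangle\!\rangle\le e^{-cN^2}$. By Lemma 4.1, any $j$ given edges are all bad with probability at most $e^{-cjN^2}$.

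Join $x$ to $y$ by at most $d$ axis-parallel segments. If $x$ and $y$ have different types, so do the two ends of one segment. Consider a two-dimensional coordinate torus containing that segment. In it, some dual circuit crossing only bad edges either surrounds one of the two ends or is non-contractible. In the second case its length is at least $L$. There are at most $Cj^23^j$ such circuits of length $j$, and summing over $j$ proves the claim. ∎

### 4.3 Latent heat

The Polyakov loop is not an operator on the physical Hilbert space, so Lemma 4.2 does not immediately give a jump in the energy. We obtain one by selecting each phase with a local perturbation.

**Proposition 4.3.** *There is $c_5>0$ with the following property. For each $\epsilon\in(0,1/2)$, if $|\kappa|$ is small and $N$ is large, then for all $\beta\in I$:*

(a) *if $\mathbb P_L(0\text{ hot})\ge\epsilon$ for infinitely many $L$, then $\mathcal E_+(\beta)\ge c_5N^2$;*

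(b) *if $\mathbb P_L(0\text{ cold})\ge\epsilon$ for infinitely many $L$, then $\mathcal E_-(\beta)\le\epsilon N^2$.*

*Proof. Step 1: the perturbations.* Replace $\beta H$ by $\beta H+tC_b$, where $\beta_*-\beta\le t\le1$. This changes the speed of the path on $b=xy$. Only $2(d-1)$ plaquettes contain $b$, so $w(\Omega)$ is multiplied by $e^{O(|\kappa|N^2)}R_b(t)$, where
$$R_b(t)=\frac{K_{\beta+t}(\Omega_x,\Omega_y)}{K_\beta(\Omega_x,\Omega_y)}\le e^{C_1|t|N^2}.\tag{4.4}$$
The same reasoning applies to two edges at once.

Our second perturbation is the site weight
$$\psi(\Omega)=\exp\Big(N^2\sum_{n\ge1}\frac{\zeta^n}n|u_n|^2\Big)=\sum_\lambda\zeta^{|\lambda|}|\chi_\lambda(\Omega)|^2,\qquad0<\zeta\le\tfrac12,$$
where the second equality is Cauchy's identity. It satisfies $1\le\psi\le e^{2\zeta N^2}$ and $\psi\le e^{\zeta N^2q}$.

Put $n_0=\lceil4/\delta^2\rceil$. By Lemma 3.1(a), a hot $\Omega$ satisfies
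$$\sum_{n\le n_0}\frac{|u_n|^2}{n^2}\ge\frac{\delta^2}4,\qquad\text{and hence}\qquad\psi\ge e^{\zeta^{n_0}\delta^2N^2/4}.\tag{4.5}$$

Let $0<h\le1$, $0<h'\le\beta_--\beta_*$ and $\zeta\le\vartheta/2$. We claim that, for some $c_4>0$,
$$\langle\!\langle R(h)\rangle\!\rangle\le1,\qquad\langle\!\langle R(h)1_{\{\Omega\text{ hot}\}}\rangle\!\rangle\le e^{-c_4hN^2},\tag{4.6}$$
$$\langle\!\langle R(-h')1_{\{\Omega,\Omega'\text{ cold}\}}\rangle\!\rangle\le e^{\eta N^2},\qquad\langle\!\langle\psi(\Omega)1_{\{\Omega\text{ cold}\}}\rangle\!\rangle\le e^{\eta N^2}.\tag{4.7}$$

The first bound follows from (3.1) and $k_{\beta+h}\le k$.

For the second, log-convexity and monotonicity give $k_{\beta+h}\le k^{1-h/T}k_T^{h/T}$. Hölder's inequality then bounds the left side by $Q_T(\mathrm{hot})^{h/(2dT)}$. Now apply Proposition 3.4(b) and Lemma 3.1(c).

The third quantity is at most $Q_{\beta_*}(\mathrm{cold})^2$, to which Proposition 3.4(a) applies.

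For the fourth, split the cold set into shells $j\le|\phi|<j+1$. By Lemma 3.1 and Proposition 3.4(a), each shell contributes at most
$$\exp\{\zeta(j+1)^2/2-\vartheta j^2/4+O(N\log N)\}.$$
There are $O(N)$ shells, so the claim follows.

We now fix $h,h',\zeta$, in this order and depending only on $d$, so that in addition
$$4C_1h\le c_3,\qquad h'\le h,\qquad C_1h'\le c_4h,\qquad4\zeta\le\min\{c_3,c_4h\}.$$
Let $b_0$ be an edge containing $0$. Call an edge *distant* if it is at distance greater than 5 from $b_0$.

*Step 2: proof of (a).* The function $\psi$ is a non-negative combination of characters. Hence
$$\Psi=\int\psi(\Omega_0)\,\mathcal G_\Omega\prod_x\mu(d\Omega_x)$$
is a non-negative combination of orthogonal projections commuting with $H$ and all $C_b$. Let $\langle\cdot\rangle^\psi$ be the state with density proportional to $\Psi e^{-\beta H}$. Set
$$Y(t)=Z_L^{-1}\operatorname{Tr}\big(\Psi e^{-\beta H-tC_b}\big).$$
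By (4.5), $Y(0)\ge\epsilon\,e^{\zeta^{n_0}\delta^2N^2/4}$ for the values of $L$ in the hypothesis.

For a distant edge $b=xy$ we have $Y(h)\le e^{\eta N^2}\mathbb E_L[\psi(\Omega_0)R_b(h)]$. Cover the configuration space by three events.

- The event that $0$ is cold contributes at most $e^{\eta N^2}$, by Lemma 4.1, (4.6) and (4.7).
- The event that $x$ is hot contributes at most $e^{(2\zeta-c_4h+\eta)N^2}$, by Lemma 4.1 and (4.6).
- The event that $0$ is hot and $x$ is cold contributes at most $e^{(2\zeta+C_1h-c_3)N^2}$, by (4.4) and Lemma 4.2.

Thus $Y(h)\le e^{\eta N^2}$. The Peierls–Bogoliubov inequality $Y(h)\ge Y(0)e^{-h\langle C_b\rangle^\psi}$ now gives $\langle C_b\rangle^\psi\ge cN^2$.

All but boundedly many edges are distant, all $C_b$ are non-negative, and the magnetic energy per site is $O(|\kappa|N^2)$. Hence $L^{-d}\langle H\rangle^\psi\ge c_5N^2$ for large $L$ in our sequence.

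The functions $\beta'\mapsto L^{-d}\log\operatorname{Tr}(\Psi e^{-\beta'H})$ are convex and converge to $\Phi$. So every limit point of $L^{-d}\langle H\rangle^\psi$ lies in $[\mathcal E_-(\beta),\mathcal E_+(\beta)]$. This proves (a).

*Step 3: proof of (b).* Let $H'=H+(h/\beta)C_{b_0}$, and let $\langle\cdot\rangle'$ be its Gibbs state on gauge-invariant functions. Let $X(t)$ be the gauge-invariant trace of $e^{-\beta H'-tC_b}$, divided by $Z_L$.

Fix a small $s>0$. By the hypothesis, Lemma 4.2 and (4.2), both endpoints of $b_0$ have $r\le s$ with probability at least $\epsilon/2$. On that event, Lemma 3.2 and $k_{\beta+h}\ge1$ give $K_{\beta+h}\ge e^{-2C_1sN^2}$, while (3.2) bounds $K_\beta$ from above. Therefore
$$X(0)\ge e^{-(4C_1s+\eta)N^2}.$$

For distant $b$ we have $X(-h')\le e^{\eta N^2}\mathbb E_L[R_{b_0}(h)R_b(-h')]$. Again there are three events.

- The event that both endpoints of $b$ are cold contributes at most $e^{\eta N^2}$, by Lemma 4.1, (4.6) and (4.7).
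- The event that $0$ is hot contributes at most $e^{(C_1h'-c_4h+\eta)N^2}$.
- The event that $0$ is cold and an endpoint of $b$ is hot contributes at most $2e^{(2C_1h-c_3)N^2}$.

Thus $X(-h')\le e^{\eta N^2}$. Since $X(-h')\ge X(0)e^{h'\langle C_b\rangle'}$,
$$\langle C_b\rangle'\le(4C_1s+\eta)N^2/h'.$$
For the boundedly many other edges, the same inequality and (4.4) give $\langle C_b\rangle'\le CN^2$.

Choose $s$ small, and then $|\kappa|$ small and $N$ large. We get $L^{-d}\langle H'\rangle'\le\epsilon N^2$ for large $L$ in our sequence. The Hamiltonian $H'$ has the same limiting function $\Phi$, so convexity proves (b). ∎

*Proof of Theorems 2.1 and 2.2.* Apply Proposition 4.3 with some $\epsilon'<\min\{c_5,1/2\}$. Define
$$S_+=\{\beta\in I:\mathcal E_+(\beta)\ge c_5N^2\},\qquad S_-=\{\beta\in I:\mathcal E_-(\beta)\le\epsilon'N^2\}.$$
The functions $\mathcal E_\pm$ are non-increasing, $\mathcal E_+$ is left-continuous and $\mathcal E_-$ is right-continuous. So both sets are closed.

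They cover $I$ by Proposition 4.3. By (4.3), $\beta_-\in S_+$ and $\beta_+\in S_-$. Since $I$ is connected, there is a point $\beta_{\rm t}\in S_+\cap S_-$.

If $\beta<\beta_{\rm t}$, then $\mathcal E_-(\beta)\ge\mathcal E_+(\beta_{\rm t})>\epsilon'N^2$. Part (b) of Proposition 4.3 therefore gives the first statement below, and part (a) gives the second in the same way:
$$\limsup_L\mathbb P_L(0\text{ cold})\le\epsilon'\ \ (\beta<\beta_{\rm t}),\qquad\limsup_L\mathbb P_L(0\text{ hot})\le\epsilon'\ \ (\beta>\beta_{\rm t}).\tag{4.8}$$
Comparison with (4.3) shows that $\beta_{\rm t}\in[\beta_1,2\beta_1]$, which lies in the interior of $I$. This proves Theorem 2.1.

For $\beta<\beta_{\rm t}$, (4.8) and Lemma 3.1(a) give $\liminf_L\mathbb E_Lq\ge\delta^2/4$. For $\beta>\beta_{\rm t}$, they combine with (4.2) to give, for any $s>0$,
$$\limsup_L\mathbb E_Lq\le\frac{s^2}2+\frac{\pi^2}{6N^2}+\frac{\pi^2}6\Big(\epsilon'+e^{(\eta-\vartheta s^2/4)N^2}\Big).$$
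This is at most $\epsilon$ if we first take $s$ and $\epsilon'$ small, and then $|\kappa|$ small and $N$ large. ∎

## 5. Breaking of centre symmetry

Here $\kappa\ge0$. The method is that of Borgs and Seiler [6], who treated the singly wound loop. We give a proof for all windings.

### 5.1 Discrete time

Let $M$ be a positive integer, $\tau=\beta/M$ and $J=N/(4\tau)$. Consider variables $U_b(s),V_x(s)\in G$, with $s\in\mathbb Z/M\mathbb Z$ and weight
$$\exp\Big\{-J\sum_{s,\,xy}\|V_x(s)U_{xy}(s+1)-U_{xy}(s)V_y(s)\|^2+\tau\kappa N\sum_{s,P}\operatorname{Re}\operatorname{Tr}U_P(s)\Big\},\tag{5.1}$$
where $\|\cdot\|$ is the Hilbert–Schmidt norm. Put $\Omega_x=V_x(1)\cdots V_x(M)$.

For fixed $N$ and $L$, the joint law of the classes of the $\Omega_x$ converges to that under $\mathbb P_L$ as $M\to\infty$. We recall the reason, with constants in this paragraph and the next allowed to depend on $N$. Gauging away all $V_x(s)$ but the last gives the path integral of Sect. 2.1, with Brownian motion replaced by a random walk. Its step density is proportional to $e^{-J\|U-1\|^2}$. The eigenvalues $\omega_\alpha$ of the step operator lie in $[0,1]$ and equal $1-\tau C_\alpha+o(\tau)$.

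The step density is at most $C\tau^{-N^2/2}$. It is at least $c\gamma_{\tau/2}$, by the Gaussian upper bound on the heat kernel [16]. Consequently
$$\sum_\alpha(\dim\alpha)^2\omega_\alpha\le C\tau^{-N^2/2},\qquad\omega_\alpha\le e^{-c\min(\tau C_\alpha,1)}.$$
These bounds show that the walk's density at each positive time converges uniformly to the heat kernel. So the finite-dimensional laws of the bridges converge. Finally, expand the bounded magnetic exponent in powers and apply dominated convergence.

### 5.2 The infrared bound

**Proposition 5.1.** *For every $n\ge1$, every $\mathbf k\in(2\pi/L)\mathbb Z^d$ and $i=1,\dots,d$,*
$$(1-\cos\mathbf k_i)\,L^{-d}\,\mathbb E_L\Big|\sum_xe^{\mathrm i\mathbf k\cdot x}\operatorname{Tr}\Omega_x^n\Big|^2\le e^{4\beta n^2}-1.$$

*Proof.* It suffices to treat (5.1), with $i=1$. Let
$$F_j=L^{-(d-1)/2}\sum_{x:\,x_1=j}e^{\mathrm i(\mathbf k_2x_2+\dots+\mathbf k_dx_d)}\operatorname{Tr}\Omega_x^n.$$
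This is a gauge-invariant holomorphic polynomial $F(v)$ in the vector $v$ of all entries of the matrices $V_x(s)$ in the slice $x_1=j$.

The links in direction 1 act as gauge transformations on the next slice. After this action, two neighbouring slices interact through the kernel
$$\mathcal K=e^{-J|v-v'|^2}\exp\Big\{\tau\kappa N\sum_{b,s}\operatorname{Re}\operatorname{Tr}U_b(s)U_b'(s)^*\Big\}.$$
Both factors are positive semidefinite, and $\mathcal K$ is invariant under simultaneous gauge transformations of the two slices. Averaging over gauge transformations and including the weights within slices gives a positive transfer operator $\mathcal S$.

Let $\xi$ have independent centred complex Gaussian entries with $E|\xi_a|^2=1/J$. Define
$$D(v,v')=\sum_{m\ge1}\frac{\langle\partial^mF(v),\partial^mF(v')\rangle}{m!\,J^m}=E\big[F(v+\xi)\overline{F(v'+\xi)}\big]-F(v)\overline{F(v')}.$$
For holomorphic polynomials $A,B$ we have
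$$E\big[e^{Jv\cdot\bar\xi+J\bar v'\cdot\xi}A(\xi)\overline{B(\xi)}\big]=e^{Jv\cdot\bar v'}E\big[A(v+\xi)\overline{B(v'+\xi)}\big],$$
as one checks on exponential generating functions. Take $A=F-F(v')$ and $B=F-F(v)$. With $a_v=e^{Jv\cdot\bar\xi}\,\overline{F(\xi)-F(v)}$, the identity becomes
$$E\big[a_v\overline{a_{v'}}\big]=e^{Jv\cdot\bar v'}\big(D(v,v')-|F(v)-F(v')|^2\big).$$

The left side is a positive semidefinite kernel. So is $e^{-J|v|^2-J|v'|^2+J\bar v\cdot v'}$. Multiplying them shows that $\mathcal K\,(D-|F-F'|^2)$ is positive semidefinite.

Average this kernel over gauge transformations of both slices, include the weights within slices, and take the trace against $\mathcal S^{L-1}$. The result is non-negative. Since (5.1) is a positive weight, it follows that
$$\mathbb E|F_0-F_1|^2\le\sup|D|,$$
with the supremum over unitary configurations.

To bound $D$, fix $m$ times $s_1,\dots,s_m$. The corresponding derivative of $\operatorname{Tr}(V(1)\cdots V(M))^n$ is a sum of at most $n^m$ tensors. Each is a tensor product of $m$ unitary matrices and has norm $N^{m/2}$. Mixed derivatives of $F$ at different sites vanish. Hence $\|\partial^mF\|^2\le(n^2MN)^m$. As $MN/J=4\beta$,
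$$\mathbb E|F_0-F_1|^2\le e^{4\beta n^2}-1.\tag{5.2}$$

Finally, let
$$\Gamma(j)=\mathbb E\,\overline{F_0}F_j=\frac{\operatorname{Tr}(\bar F\mathcal S^jF\mathcal S^{L-j})}{\operatorname{Tr}\mathcal S^L}.$$
This function is real, even and $L$-periodic. By the spectral theorem it is convex on $\{0,\dots,L\}$.

The numbers $2\Gamma(j)-\Gamma(j+1)-\Gamma(j-1)$ sum to zero over a period. They are non-positive except at $j=0$, where the value is $\mathbb E|F_0-F_1|^2$. So their Fourier transform, which is $(2-2\cos\mathbf k_1)\widehat\Gamma(\mathbf k_1)$, is at most $2\,\mathbb E|F_0-F_1|^2$. Together with (5.2), this proves the claim. ∎

*Proof of Theorem 2.3.* For $d\ge3$, the sum $L^{-d}\sum_{\mathbf k\ne0}[\sum_i(1-\cos\mathbf k_i)]^{-1}$ is bounded uniformly in $L$. Parseval's identity and Proposition 5.1 give
$$\mathbb E_L\Big|L^{-d}\sum_xu_n(\Omega_x)\Big|^2\ge\mathbb E_L|u_n(\Omega_0)|^2-Ce^{4\beta n^2}N^{-2}.$$
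Sum over $n\le n_0$. For $\beta\in[\beta_-,\beta_{\rm t})$, (4.5) and (4.8) show that the lower limit of the sum is at least $\delta^2/8-CN^{-2}$. This exceeds $\delta^2/16$ for large $N$. ∎
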